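# Borel universality of hyperbolic flows and the Borel classification of geodesic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Krieger's embedding theorem for mixing hyperbolic flows: every free ergodic flow of smaller entropy is realized by an invariant measure. For exponentially mixing basic sets, and for three-dimensional Reeb flows of positive entropy, we embed Borel flows without discarding any orbit. Consequently, the geodesic flows of two closed negatively curved manifolds are Borel isomorphic if and only if the manifolds have the same length spectrum. An example shows that, unlike in discrete time, mixing alone does not give Borel universality.

## 1. Introduction

A *Borel flow* is a Borel action of ℝ on a standard Borel space. It is *free* if it has no fixed or periodic points. An *embedding* is an injective Borel map $f$ with $f\varphi_t=\varphi_tf$ at every point and for every $t$; no time change is allowed. An invariant Borel set is *null* if it carries no invariant probability measure. Let $h(X)$ be the supremum of the entropies of the invariant probability measures, with $h(X)=0$ if there are none.

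A flow $Y$ with $0<h(Y)<\infty$ is **Borel universal** if it admits an embedding of every free Borel flow $X$ whose ergodic probability measures all have entropy less than $h(Y)$. It is **almost Borel universal** if this holds after removing a null set from $X$.

The question of which systems are universal goes back to Krieger; see [QS, §1] and [B+, Question 5.5]. We treat it, together with the Borel isomorphism problem, for the classical flows of hyperbolic dynamics.

### Previous results

In discrete time, Hochman [H1, H2] extended Krieger's theorem [Kr] by proving that mixing shifts of finite type are Borel universal, and that entropy classifies their free parts. Boyle and Buzzi [BB] classified surface diffeomorphisms up to sets that are negligible for all ergodic measures of positive entropy.

Quas and Soo [QS] embedded ergodic transformations in the *time-one map* of a mixing Hölder suspension, and of the geodesic flow of a negatively curved surface. Burguet [Bu2] and Chandgotia–Meyerovitch [CM] proved almost Borel universality for homeomorphisms with non-uniform specification. These embeddings commute only with integer times.

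For actions of ℝ, Rudolph [Ru] represented ergodic flows under a two-valued roof, with a generator when the entropy permits. Slutsky [Sl] obtained two-valued roofs for Borel flows, and Burguet [Bu1] developed generators for topological flows. To my knowledge, even ergodic universality *as a flow* was not known for any geodesic flow, nor was the Borel classification of these flows.

### New results

Smooth means $C^\infty$. A *basic set* is a compact, locally maximal, transitive hyperbolic set of a smooth flow which has no fixed points and is not a single orbit. A *hyperbolic flow* is either a basic set or a Hölder suspension of an infinite irreducible shift of finite type.

**Theorem A.** Every topologically mixing hyperbolic flow $Y$ is almost Borel universal. Every free ergodic probability preserving flow of entropy less than $h(Y)$ is isomorphic to $Y$ with a fully supported invariant measure.

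**Theorem B.** The following flows are Borel universal.

1. Every basic set that mixes exponentially for the equilibrium state of some Hölder potential.
2. Every smooth Reeb flow of positive entropy on a closed 3-manifold.

By Liverani [Li], case 1 includes all contact Anosov flows on closed connected manifolds, hence geodesic flows in negative curvature in every dimension. By Tsujii–Zhang [TZ], it includes all smooth mixing Anosov flows in dimension three. Case 2 includes the geodesic flow of any closed surface with positive topological entropy, with no curvature assumption.

**Theorem C.** Two flows from Theorem B have Borel isomorphic free parts if and only if they have the same entropy and the same number of ergodic measures of maximal entropy.

The geodesic flows of two closed connected negatively curved manifolds are Borel isomorphic if and only if the manifolds have the same length spectrum.

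Here the length spectrum is the multiset of lengths of oriented primitive closed geodesics. Thus Vignéras's isospectral, non-isometric hyperbolic surfaces [Vi] have Borel isomorphic geodesic flows, although a topological conjugacy would force an isometry [Ot].

**Theorem D.** There is a topologically mixing Hölder suspension of the full 2-shift that is not Borel universal. A free linear flow on $\mathbb T^2$ fails to embed in it.

### Method and credit

We start from the key idea of [Bu1]: pass to a well-chosen cross-section, control the entropy of the return map by Abramov's formula, apply a discrete generator theorem, and use markers to write the resulting symbols into blocks of prescribed duration. In [Bu1, §4] the timing error is absorbed into the roof function. Here the roof belongs to the target, so the error has to be cancelled.

Two further ideas come from Slutsky [Sl]: separating sparse from non-sparse orbits, and retaining freedom of choice from one scale to the next. The fillers in §3 adapt those of Quas–Soo [QS]. The passage from universality to classification follows Hochman [H1]. The main new ingredient is a non-concentration property of orbit lengths, which makes timing corrections possible on orbits with no long gaps (§§4–5).

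## 2. Preliminaries

### 2.1. Borel flows

A *section* of a free Borel flow is a Borel set $S$ whose visiting times on each orbit are unbounded in both directions, with gaps bounded below by a positive constant. Write $T$ for its return map and $\tau$ for its return time. A *generator* is a Borel map $\chi$ from $S$ to a finite set such that the *name* $(\chi(T^ic))_{i\in\mathbb Z}$ determines $c$. We use the following facts.

**(F1)** Sections exist [Wa]. For every $Q$, an aperiodic Borel automorphism has a Borel set that meets every orbit and has all return times in $\{Q,Q+1\}$ [H2, §3]. Consequently, for any $L>0$ there is a section with $L\le\tau\le L+1$: first make every gap $g$ at least $L(L+1)$, then cut it into $\lfloor g/L\rfloor$ equal parts.

**(F2)** Invariant probabilities $\nu$ of the flow correspond to $T$-invariant probabilities $\mu$ with $\int\tau\,d\mu<\infty$. Abramov's formula reads $h_\mu(T)=h_\nu(\varphi_1)\int\tau\,d\mu$.

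**(F3)** Let $K\ge2$. If $T$ is aperiodic and all its invariant probabilities, if any, have entropy less than $\log K$, then $T$ has a generator with $K$ values [H2, Theorem 1.1 and Corollary 1.2].

**(F4)** Let $0<t_1<t_2<\cdots\to h$, and suppose all ergodic measures of $X$ have entropy less than $h$. Then $X$ splits into invariant Borel *slices* $X_j$, whose ergodic entropies lie in $[0,t_1]$ for $j=1$ and in $(t_{j-1},t_j]$ for $j>1$. This follows from the uniform ergodic decomposition [Va] and the Borel dependence of entropy on the measure.

A free flow is *sparse* if it has a section whose return times are unbounded along every forward and every backward orbit.

**Lemma 1.** For $k\ge1$, let $S_k\subset S$ be sections whose consecutive points are at least $2^k$ iterates of $T$ apart. Measuring distance in iterates of $T$, put
$$S'=\{c\in S:\ \liminf_k \operatorname{dist}(c,S_k)/k\le1\}.$$
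Then $S'$ is $T$-invariant, the flow over $S'$ is null, and the flow over $S\setminus S'$ is sparse. In particular, every free flow is the disjoint union of a sparse flow and a null flow.

*Proof.* Invariance is clear. For any $T$-invariant probability, the set $\{\operatorname{dist}(\cdot,S_k)\le2k\}$ has measure at most $(4k+1)2^{-k}$. So $S'$ has measure zero by Borel–Cantelli.

On an orbit outside $S'$, take the least $k_0$ for which the set
$$\{c:\ \operatorname{dist}(c,S_k)>k\ \text{ for all }k\ge k_0\}$$
is nonempty. If this set is unbounded in both directions, it has arbitrarily long gaps in both directions. Otherwise let $c_0$ be its first point, or its last point if it has no first, and use $\{T^{\pm n^2}c_0:n\ge0\}$ instead. These choices are Borel. The last assertion follows from (F1). ∎

### 2.2. Symbolic flows

Let $Y$ be a hyperbolic flow. By [Bo, BR] there are an edge shift $(\Sigma,\sigma)$ on a strongly connected finite graph, a positive Hölder roof $r$, and a continuous equivariant surjection $\pi$ from the suspension $\Sigma_r$ onto $Y$, with the following properties. If $Y$ is already a suspension, $\pi$ is just a recoding.

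**(B1)** The map $\pi$ is boundedly finite-to-one, so $h(\Sigma_r)=h(Y)$. The map $y\mapsto\pi(y,0)$ is Hölder.

**(B2)** There is a path $w_*$ such that $\pi$ is injective on the set of $(y,s)$ for which $w_*$ occurs in $y$ infinitely often in both directions.

Indeed, $\pi$ is injective off the orbits of two proper closed sets, one forward invariant and one backward invariant [BR, §3]. Choose $w_*$ so that an occurrence of it forces a visit to the complement of each.

**(B3)** If $Y$ is topologically mixing, then $\Sigma_r$ is *non-arithmetic*: its periods lie in no discrete subgroup of ℝ.

Fix a vertex with two outgoing edges. A *loop* is a closed path at this vertex, and a *petal* is a first-return loop. Concatenations of loops factor uniquely into petals. Fix distinct petals $\alpha,\beta$, and extend $w_*$ to a loop.

By Sinai's lemma [PP], $r$ is cohomologous, by a continuous transfer function, to a Hölder function $\rho$ depending only on coordinates $\le0$. If a finite path $w$ follows a left-infinite path $P$, let $\ell(w|P)$ be the sum of $\rho$ over the positions of $w$. Then
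$$\ell(uv|P)=\ell(u|P)+\ell(v|Pu),\qquad |\ell(w|P)-\ell(w|P')|\le V(s):=C\theta^s \tag{1}$$
whenever $P$ and $P'$ have the same last $s$ edges. Here $\theta\in(0,1)$ is a common Hölder rate for $r$, $\rho$ and $\pi$. The letter $C$ denotes constants that may change from line to line. For a loop $w$, put $\ell(w)=\ell(w|\cdots\beta\beta)$. Then $b:=\ell(\beta)>0$ is the period of $\beta$.

Gibbs measures $m$ on $\Sigma$ always have Hölder potentials. For a path $w$ of $n$ edges, $m[w]$ lies between two exponentially decaying functions of $n$. For concatenable paths, $m[uv]\asymp m[u]m[v]$.

**Lemma 2.** Let $S$ be a section of $X$, and let $c\mapsto w(c)$ be a Borel assignment of loops. Put
$$y(c)=\cdots w(T^{-1}c)\,.\,w(c)\,w(Tc)\cdots.$$
Suppose that for every $c$ the numbers
$$\ell\big(w(c)\cdots w(T^{n-1}c)\,\big|\cdots w(T^{-1}c)\big)-\sum_{i=0}^{n-1}\tau(T^ic),\qquad n\ge1,$$
are bounded. Then there is an equivariant Borel map $f:X\to\Sigma_r$ sending the orbit of $c$ to the orbit of $(y(c),0)$. It is an embedding if no $y(c)$ is periodic and the shift orbit of $y(c)$ determines the $T$-orbit of $c$.

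*Proof.* Let $D(c)$ be the sum of $r$ over the positions of $w(c)$ in $y(c)$, minus $\tau(c)$. Its Birkhoff sums are bounded on each orbit. Hence $u=\limsup_n\sum_{i<n}D\circ T^i$ is a finite Borel function with $u=D+u\circ T$. Define
$$f(\varphi_tc)=\varphi_{t+u(c)}(y(c),0).$$
The equation for $u$ says exactly that the definitions based at $c$ and at $Tc$ agree. Under the last hypotheses, $f$ separates orbits and is injective on each orbit. ∎

**Lemma 3.** Let $m$ be a Gibbs measure. There is $C$ such that, for arbitrarily large $N$, there are $t\in[N/C,CN]$ and a nonempty set $B$ of loops of $N$ edges with the following properties. No $d\in B$ contains $\alpha^p$, where $p=\lceil\sqrt N\rceil$, and
$$t\le\ell(d)\le t+1,\qquad m[d]\ge\frac1{CN^2|B|}\qquad(d\in B).$$

*Proof.* By the mean ergodic theorem, the total mass of the loops of $N$ edges is bounded away from zero along a sequence of $N$. Those containing $\alpha^p$ have mass at most $Nm[\alpha^p]$, which tends to zero. Divide the remaining loops into $O(N^2)$ classes according to $\lfloor\ell(d)\rfloor$ and $\lfloor\log m[d]\rfloor$. Take a class of largest mass. ∎

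## 3. Sparse flows and Theorem A

In this section $\Sigma_r$ is non-arithmetic and $h=h(\Sigma_r)$. For a loop $F$, put
$$\lambda(F)=\lim_{j\to\infty}\big(\ell(F\beta^j)-jb\big).$$
By (1), the limit exists and the $j$th term is within $V(j)$ of it.

**Lemma 4.** For every $k\ge1$ there is a finite set $\mathcal F_k$ of loops, each containing all paths of $k$ edges, such that $\lambda(\mathcal F_k)$ is $2^{-k}$-dense modulo $b$.

*Proof.* By (1),
$$\lambda(F\beta^jF')\longrightarrow\lambda(F)+\lambda(F')\pmod b. \tag{2}$$
So the closure $\Gamma$ of the values of $\lambda$ in $\mathbb R/b\mathbb Z$ is a closed subsemigroup, hence a subgroup. For a closed path $\gamma$ and connecting paths $u,v$, the differences $\lambda(u\gamma^{n+1}v)-\lambda(u\gamma^nv)$ tend to the period of $\gamma$. By non-arithmeticity, $\Gamma$ is the whole circle.

Now fix in (2) a loop $F$ containing all paths of $k$ edges, and vary $j$ and $F'$. The resulting values are dense, and compactness gives a finite set. ∎

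**Proposition 5.** Every sparse flow $X$ with $h(X)<h$ embeds in $\Sigma_r$, in such a way that every sequence in the image contains every finite path infinitely often in both directions.

*Proof.* **Step 1: the words.** Apply Lemma 3 to the Gibbs measure of $-hr$. This potential has pressure zero, so $m[d]\asymp e^{-h\ell(d)}$. Therefore
$$\log|B|\ge ht-O(\log t). \tag{3}$$
We fix $N$ in Step 2. Let $n_k$ be $k$ plus the largest number of petals in a member of $\mathcal F_k$, and put $p_k=p+n_k$. A *word of level $k$* has the form
$$w=d\,\beta\,\alpha^{p_k}\beta^k\,F\,\beta^j,\qquad d\in B,\quad F\in\mathcal F_k,\quad j\ge p_k. \tag{4}$$
For any past $P$, the length $\ell(w|P)$ is within $2V(k)$ of
$$\ell(d\beta\alpha^{p_k}\beta^k|P)+\lambda(F)+jb.$$
By Lemma 4, there are constants $C_0$ and $g_1<g_2<\cdots\to\infty$, independent of $N$, with the following property. Given $P$, $d$ and a real number $x\ge t+C_0p+g_k$, one can choose $F$ and $j$ so that
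$$|\ell(w|P)-x|\le e_k:=2^{-k}+2V(k). \tag{5}$$
Put $E=\sum_{k\ge1}(e_k+V(k))$ and $L=t+C_0p+g_1+E$. Then $L/t\to1$ as $N\to\infty$.

**Step 2: the section.** Choose $\eta\in(0,1)$ with $h(X)<(1-\eta)h$. By (3), we can fix $N$ so that $\log|B|>h(X)L/(1-\eta)$.

Take a section witnessing sparseness, and keep only the points followed by a gap of length at least $L/\eta$. In each resulting gap, of length $g$ and starting at $c$, place the points
$$\varphi_{iL}c,\qquad 0\le i\le\lfloor(1-\eta)g/L\rfloor.$$
The last new gap has length at least $\eta g\ge L$. So the new section $S$ has $\tau\ge L$, and its return times are still unbounded in both directions.

The average of $\tau$ within each old gap is at most $L/(1-\eta)$. By Kac's formula, $\int\tau\,d\mu\le L/(1-\eta)$ for every $T$-invariant probability $\mu$. Now (F2) and (F3) give a generator $\chi:S\to B$.

**Step 3: timing.** Define the level $k(c)$ of $c\in S$ as the largest $k$ with $\tau(c)\ge t+C_0p+g_k+E$. Let $c^*$ be the nearest earlier point of strictly higher level. Let $c_1,\dots,c_n=c$ be the points after $c^*$, up to and including $c$.

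By induction on $n$, we choose a word $w(c)$ of level $k(c)$, with $d=\chi(c)$, such that
$$\Big|\ell\big(w(c_1)\cdots w(c_n)\big)-\sum_{i=1}^n\tau(c_i)\Big|\le e_{k(c)}. \tag{6}$$

The words $w(c_i)$ with $i<n$ have already been chosen. If $n>1$, the chain $c_{n-1},c_{n-1}^*,c_{n-1}^{**},\dots$ reaches $c^*$. It cuts $c_1,\dots,c_{n-1}$ into segments of the kind appearing in (6), at most one for each level.

A segment of level $k$ is preceded by at least $k$ copies of $\beta$. By (1) and (6), its timing error in that context is at most $e_k+V(k)$. Thus the total error before $c$ is at most $E$. The length required of $w(c)$ is therefore at least $\tau(c)-E$, and (5) provides the word. Taking the first suitable word makes the choice Borel.

In the full concatenation, the chains starting from any two points eventually merge. The same estimate bounds the timing error between those points by $2E$. So Lemma 2 gives an equivariant Borel map.

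**Step 4: decoding.** Call a maximal run of the petal $\alpha$ *long* if it has at least $p$ petals. Every long run is either a *principal* run $\alpha^{p_k}$ displayed in (4), or lies inside some $F$.

A long run is principal if and only if it is separated from each earlier long run by more petals than that earlier run contains. Indeed, a run inside $F$ is separated from the preceding principal run by at most $n_k\le p_k$ petals. On the other hand, every long run in a word of level $k$ has at most $p_k$ petals, and that word ends with $\beta^{p_k}$.

Thus the sequence determines its principal runs. The $N$ edges preceding each corresponding $\beta\alpha^{p_k}$ give the name of $c$, up to shift, and hence the $T$-orbit of $c$.

Finally, levels are unbounded in both directions, so every path occurs infinitely often in both directions. In particular the sequence is not periodic, and the map is an embedding. ∎

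**Proof of Theorem A.** Slice $X$ by (F4). By Lemma 1, each slice is sparse off a null set. By (B2), (B3) and Proposition 5, its sparse part embeds in $Y$, with every image orbit dense.

The images of different slices have null intersection, since their ergodic entropies lie in disjoint intervals. Removing the preimages of these intersections proves the first assertion.

For the second, take a Borel model carrying only the given ergodic measure [Va]. The image measure has full support because it is carried by dense orbits. ∎

## 4. Null flows

For $y\in\Sigma$ and a path $w$ of $n$ edges, let $y[w]$ be $y$ with $y_0\cdots y_{n-1}$ replaced by $w$. For sequences that differ in finitely many places, put
$$\Lambda(y,z)=\sum_{i\in\mathbb Z}\big(r(\sigma^iz)-r(\sigma^iy)\big).$$
This is an additive cocycle, and it is unchanged if $r$ is replaced by $\rho$. Throughout this section we assume the following *non-concentration* condition.

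> **(NC)** There are a Gibbs measure $m$ and constants $a,C>0$ such that, for all $y\in\Sigma$ and $n\ge1$, the paths $w$ of $n$ edges with $y[w]\in\Sigma$ and $\Lambda(y,y[w])=0$ have total mass at most $Ce^{-an}$.

By the cocycle identity, the same bound holds for every level set of $w\mapsto\Lambda(y,y[w])$.

Condition (NC) implies non-arithmeticity. Each value of $\Lambda$ is a limit of differences of periods, obtained by closing up both sequences in the same way far from the origin. If the periods lay in a discrete subgroup, the loops of $N$ edges would fall into $O(N)$ level sets. Their total mass would then tend to zero, contrary to the proof of Lemma 3.

**Theorem 6.** Under (NC), every free Borel flow $X$ with $h(X)<h(Y)$ embeds in $Y$.

### 4.1. An alphabet that permits small corrections

Let $A$ be a finite set of loops, regarded as symbols. For $y\in A^{\mathbb Z}$, put $R(y)=\ell(y_0|\cdots y_{-2}y_{-1})$. Define $y[v]$ and $\Lambda$ on $A^{\mathbb Z}$ as above, with $R$ in place of $r$.

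**Lemma 7.** There are $L>0$ and an alphabet $A=A_0^+\sqcup A_0^-\sqcup A_1^+\sqcup A_1^-$, whose four parts have the same size $K\ge4$, such that:

(a) Every symbol contains $w_*$. Bi-infinite concatenations of symbols parse uniquely, and all omit some fixed path.

(b) $R(y)\le L-1$ if $y_0$ has sign $-$, and $R(y)\ge L+2$ if $y_0$ has sign $+$.

(c) For every $y\in A^{\mathbb Z}$, each level set of $v\mapsto\Lambda(y,y[v])$ on $A^n$ has at most $C(K/4)^n$ elements.

*Proof.* Apply Lemma 3 to the measure in (NC), with $N$ large. Since $m[d]$ is exponentially small in $N$, the set $B$ is large. Choose disjoint $B_0,B_1\subset B$ of size $K=\lfloor|B|/2\rfloor$. Put $u=\alpha^p\beta w_*\beta$ and
$$A_i^-=\{ud\beta:d\in B_i\},\qquad A_i^+=\{ud\beta^{j_0}:d\in B_i\}.$$
For large $N$, the runs $\alpha^p$ mark exactly the beginnings of symbols, and $\alpha^{p+1}$ never occurs. This gives (a).

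In any context, the length of $ud\beta^j$ is within $3V(0)+1$ of $\ell(u)+t+jb$. A sufficiently large $j_0$, independent of $N$, therefore gives (b) for a suitable $L$.

Every $v\in A^n$ has mass at least $(e^{-C\sqrt N}/K)^n$, with $C$ independent of $N$. Its number of edges is at least $nN$ and takes one of $n+1$ values. For words with the same number of edges, the cocycles on $A^{\mathbb Z}$ and on $\Sigma$ agree. By (NC), a level set has at most
$$(n+1)\,Ce^{-aNn}\big(Ke^{C\sqrt N}\big)^n$$
elements. For large $N$ this proves (c). ∎

**Lemma 8.** For every $\delta>0$ there is $n_0$ such that each $n\ge n_0$ admits $\delta'>0$ and $s$ with the following property. For every $y\in A^{\mathbb Z}$ and every $\mathcal G\subset A^n$ with $|\mathcal G|\ge(K/2)^n$, there are $v,v'\in\mathcal G$ such that
$$\delta'\le\Lambda(z[v],z[v'])\le\delta$$
for all $z$ agreeing with $y$ on $[-s,0)\cup[n,n+s)$.

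*Proof.* By Lemma 7(c), the function $\Lambda(y,y[\cdot])$ takes at least $2^n/C$ values on $\mathcal G$. They lie in an interval of length $O(n)$. For large $n$, two of them differ by a positive amount smaller than $\delta$.

Thus, for fixed $\mathcal G$, the open sets
$$\{y:\ \delta'<\Lambda(y[v],y[v'])<\delta\},\qquad v,v'\in\mathcal G,\quad \delta'>0,$$
cover $A^{\mathbb Z}$. A finite subcover and a Lebesgue number give $\delta'$ and $s$. There are only finitely many $\mathcal G$ for each $n$. ∎

### 4.2. The inductive construction

**Proposition 9.** Every free null flow is the disjoint union of a sparse flow and a flow that embeds in $\Sigma_r$ using only concatenations of symbols of $A$.

*Proof.* Choose a section $S$ with $L\le\tau\le L+1$. Its return map has no invariant probability, so it has a generator $\chi:S\to\{0,1\}$.

We describe the construction on one $T$-orbit, identified with ℤ. No step uses the origin. Each unspecified choice is the first element of a finite list satisfying Borel conditions, and all numerical parameters are common to all orbits. The construction is therefore Borel and equivariant.

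For $y\in A^{\mathbb Z}$, define the *discrepancy*
$$\Delta_y(i,j)=\sum_{l=i}^{j-1}\big(R(\sigma^ly)-\tau(l)\big).$$
It depends only on the coordinates of $y$ before $j$. From (1),
$$|\Delta_y(i,j)-\Delta_z(i,j)|\le V(s)\quad\text{if $y=z$ on }[i-s,j), \tag{7}$$
$$|\Delta_z(i,j)-\Delta_y(i,j)-\Lambda(y,z)|\le V(s)\quad\text{if $y=z$ outside }[i,j-s). \tag{8}$$

Fix real numbers $K=K_0>K_1>\cdots>K/2$. Choose $\varepsilon_0\ge V(0)$ that bounds $|R-\tau|$, and put $\varepsilon_k=2^{-k}\varepsilon_0$.

We construct sections $S=S_0\supset S_1\supset\cdots$. A *$k$-block* is an interval $I=[i,j)$ between consecutive points of $S_k$. Each $k$-block receives two sets of words $\mathcal W_k^\pm(I)\subset A^I$. A sequence is *$k$-admissible* if its restriction to every $k$-block belongs to one of that block's two sets.

We require the following, for some $\delta_k>0$ and some integer $s_k\ge3k$ with $V(s_k)\le\varepsilon_k$.

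- **(P1)** The lengths of the $k$-blocks are bounded and at least $2^k$, and $|\mathcal W_k^\pm(I)|\ge K_k^{|I|}$.
- **(P2)** All $k$-admissible sequences agree on $[l-s_k,l+s_k)$ for each $l\in S_k$.
- **(P3)** If $y$ is $k$-admissible and $y|_I\in\mathcal W_k^\pm(I)$, then $\delta_k\le\pm\Delta_y(i,j)\le\varepsilon_k$.
- **(P4)** For $k\ge1$, every $k$-admissible $y$ is $(k-1)$-admissible. Moreover, $|\Delta_y(i,l)|\le16\varepsilon_{k-1}$ for every $k$-block $[i,j)$ and every $l\in S_{k-1}\cap[i,j]$.

For $k=0$, take $\mathcal W_0^\pm(\{i\})=A^\pm_{\chi(i)}$, $s_0=0$ and $\delta_0=1$.

Suppose level $k$ has been constructed. By (P2) and (7), any two $k$-admissible sequences $y,z$ satisfy
$$|\Delta_y(i,l)-\Delta_z(i,l)|\le\varepsilon_k\quad\text{if $i\in S_k$ and $y=z$ on }[i,l). \tag{9}$$

**Step 1: greedy fillings.** Fix a reference point $i\in S_k$ and a $k$-admissible past. Fill successive $k$-blocks as follows. On the block starting at $l$, use any word of $\mathcal W_k^+$ if $\Delta(i,l)\le0$, and any word of $\mathcal W_k^-$ otherwise. Call such fillings *greedy*.

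By (P3), a discrepancy of absolute value at most $\varepsilon_k$ keeps that bound at the end of each block. A larger one decreases in absolute value by at least $\delta_k$. By (P1), a run of $k$-blocks of total length $n$ has at least $K_k^n$ greedy fillings.

**Step 2: parameters.** Make the following choices in order.

- Put $\delta=\varepsilon_{k+1}/8$, and choose an integer $M\ge\max(n_0(\delta),2\varepsilon_k/\delta_k)$.
- Runs of $M$ consecutive $k$-blocks have only finitely many possible lengths. Take $\delta'$ and $s$ from Lemma 8 that work for all of them.
- Choose $s_{k+1}\ge\max(s,3k+3)$ with $V(s_{k+1})\le\delta$, and choose $J$ with $J\delta'\ge4\varepsilon_k$.
- By (F1), choose $S_{k+1}\subset S_k$ so that each $(k+1)$-block consists of $Q$ or $Q+1$ consecutive $k$-blocks. Here $Q$ is large, as specified in Step 5.

Cut each $(k+1)$-block $I=[i,j)$ into consecutive intervals
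$$E_0,\ Z,\ G_1,\ E_1,\ \dots,\ G_{2J},\ E_{2J}.$$
Each *buffer* $E_n$ consists of $s_{k+1}$ of the $k$-blocks. Each *switch* $G_n$ consists of $M$ of them. The interval $Z$ consists of the remaining ones, at least $M$ in number.

Every buffer has a *standard filling*, defined as follows. Start with the sequence that uses the first allowed word on every $k$-block. Refill the buffer greedily, with its left endpoint as reference point, always taking the first permitted word.

By (9), in any $k$-admissible context the standard filling has discrepancy at most $2\varepsilon_k$ in absolute value, from its left endpoint to each of its points of $S_k$, including its right endpoint.

**Step 3: a preliminary filling.** Start with the standard fillings on all buffers of the orbit, and the first allowed words elsewhere. Inside $I$, work from left to right with reference point $i$.

Give $Z$ an arbitrary greedy filling. On reaching $G_n$, apply Lemma 8 to the set of its greedy fillings, obtaining $v_n$ and $v_n'$. The $s$ symbols on either side of $G_n$ lie in buffers or in $Z$, and will not change again. Install $v_n$ if $n\le J$, and $v_n'$ if $n>J$.

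Call the result $y$. At the end of $Z$ and of each switch, the absolute discrepancy is at most $\varepsilon_k$, by the choice of $M$. A buffer adds at most $2\varepsilon_k$. Hence
$$|\Delta_y(i,l)|\le3\varepsilon_k\qquad(l\in S_k\cap[i,j]). \tag{10}$$

**Step 4: tuning.** Exchanging the two words at one of the first $J$ switches increases $\Lambda(y,\cdot)$ by an amount in $[\delta',\delta]$. Exchanging them at one of the last $J$ switches decreases it by such an amount. This holds whatever the states of the other switches.

Fix a sign and put $x=\pm\varepsilon_{k+1}/2$. By (10), $|x-\Delta_y(i,j)|\le\frac{13}{4}\varepsilon_k$. Change switches of the appropriate kind from left to right, stopping at the first sequence $y'$ with
$$|\Delta_y(i,j)+\Lambda(y,y')-x|\le\delta. \tag{11}$$
There are enough switches because $J\delta'\ge4\varepsilon_k$. Every intermediate sequence $y''$ satisfies $|\Lambda(y,y'')|\le4\varepsilon_k$.

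Let $\mathcal W_{k+1}^\pm(I)$ consist of the words $y'|_I$ obtained from all greedy fillings of $Z$.

**Step 5: verification.** The difference $|I|-|Z|$ is bounded independently of $Q$. So $K_k^{|Z|}\ge K_{k+1}^{|I|}$ for large $Q$, which gives (P1). The standard fillings of the first and last buffers give (P2).

The sequences $y$ and $y'$ agree on the last buffer. By (8) and (11), $|\Delta_{y'}(i,j)-x|\le2\delta$. Every $(k+1)$-admissible sequence agrees with $y'$ on the buffer preceding $I$. By (7), placing $y'|_I$ in such a sequence changes its discrepancy by at most $\delta$ more. Since $x=\pm4\delta$ and $\varepsilon_{k+1}=8\delta$, property (P3) holds with $\delta_{k+1}=\delta$.

All the new words are concatenations of allowed level-$k$ words. To finish (P4), let $l\in S_k\cap[i,j]$.

Suppose first that $l$ is not interior to a changed switch. Let $y''$ be the intermediate sequence containing exactly the changes to the left of $l$. By (P2), $y$ and $y''$ agree outside $[i,l-s_k)$. So (8) and (10) give
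$$|\Delta_{y'}(i,l)|=|\Delta_{y''}(i,l)|\le(3+4+1)\varepsilon_k.$$

Now suppose that $l$ is interior to a changed switch starting at $g$. The new word there was a greedy filling for the past of $y$. In that context its discrepancy from $g$ to $l$ is at most $6\varepsilon_k$ in absolute value. By (9), it is at most $7\varepsilon_k$ in $y'$. Adding the bound for $[i,g)$ gives $|\Delta_{y'}(i,l)|\le15\varepsilon_k$.

Changing the context before $i$ costs at most another $\varepsilon_k$, by (9). This proves (P4) and completes the induction.

**Step 6: the limit.** The sets of $k$-admissible sequences are nonempty, compact and decreasing. Let $y$ lie in their intersection.

Given $i<j$, let $i_k$ and $j_k$ be the last points of $S_k$ not exceeding $i$ and $j$. By (P4), $|\Delta_y(i_{k+1},i_k)|\le16\varepsilon_k$, and likewise for $j$. For large $k$, the points $i_k$ and $j_k$ are equal or consecutive in $S_k$. With (P3), this gives
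$$|\Delta_y(i,j)|\le\varepsilon_0+32\sum_{k\ge0}\varepsilon_k. \tag{12}$$

Apply Lemma 1 to the sections $S_k$. The flow over $S\setminus S'$ is sparse. On an orbit in $S'$, every point is within distance $2k$ of $S_k$ for infinitely many $k$. By (P2), the sequence $y$ is then unique, and each coordinate is determined at a finite stage. It therefore defines a Borel assignment $w:S'\to A$.

By (12), Lemma 2 applies. Concatenations parse uniquely, and $w(c)\in A^\pm_{\chi(c)}$, so the image determines the name of $c$. Names are not periodic, because $\chi$ is a generator and $T$ is aperiodic. The map is therefore an embedding. ∎

**Proof of Theorem 6.** Split $X$ into a sparse and a null flow, and split the null flow by Proposition 9. Embed the union of the two sparse parts by Proposition 5, and the remaining part by Proposition 9.

Sequences in the first image contain every path, while those in the second omit a fixed path. So the images are disjoint. All these sequences contain $w_*$ infinitely often in both directions. By (B2), composing with $\pi$ gives an embedding in $Y$. ∎

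## 5. Verifying non-concentration

### 5.1. Exponential mixing

An invariant probability $\nu$ *mixes exponentially* if there is $c>0$ such that
$$\Big|\int f\cdot(g\circ\varphi_t)\,d\nu-\int f\,d\nu\int g\,d\nu\Big|\le Ce^{-ct}\|f\|_{\rm Lip}\|g\|_{\rm Lip}\qquad(t\ge0).$$

**Proposition 10.** If a basic set mixes exponentially for the equilibrium state $\nu$ of a Hölder potential, then its coding satisfies (NC).

*Proof.* We use two standard facts [BR, Fr].

- The measure $\nu$ is the image under $\pi$ of the normalized measure $m\times\mathrm{Leb}$, for a Gibbs measure $m$.
- The measure $\nu$ has the Gibbs property. For small fixed $\zeta>0$, the points that $\zeta$-shadow an orbit segment coded by a path $u$ form a set of measure at most $Cm[u]$.

Fix a large constant $C_1$. For a path $u$ of $2k$ edges, with $k$ large, put
$$P_u=\{\varphi_s\pi(z,0):\ z_{[-k,k)}=u,\ |s|\le C_1\theta^k\}.$$
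Let $\widetilde P_u$ be its $e^{-C_2k}$-neighbourhood in $Y$. We claim that, for $C_2$ large enough,
$$\nu(\widetilde P_u)\le C\theta^km[u]. \tag{13}$$

The flow expands distances at most exponentially, and $r$ and $\pi$ are Hölder. So for large $C_2$, the set $\widetilde P_u$ has diameter $O(\theta^k)$. Moreover, all its points $\zeta/2$-shadow one orbit segment coded by $u$ with a bounded number of edges deleted at each end.

For a small fixed $s_0$, the translates $\varphi_s\widetilde P_u$ with $0\le s\le s_0$ therefore lie in one set of measure at most $Cm[u]$. There are no fixed points, so $d(x,\varphi_sx)\ge s/C$ for these $s$. Hence at least $1/(C\theta^k)$ of the translates are pairwise disjoint. This proves (13).

Now fix $y$ and $n$, and let $\Xi$ be the mass to be bounded in (NC). Put
$$u=y_{[-2k,0)},\qquad v=y_{[n,n+2k)},\qquad t=\sum_{i=-k}^{n+k-1}r(\sigma^iy).$$
Suppose $\Lambda(y,y[w])=0$ and $z_{[-2k,n+2k)}=uwv$. The sum of $r(\sigma^iz)$ over $[-k,n+k)$ differs by $O(\theta^k)$ from the same sum for $y[w]$. That sum in turn differs from $t$ by the tails of the series $\Lambda(y,y[w])$, which are also $O(\theta^k)$.

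So, if $C_1$ was chosen large enough, $\pi(\sigma^{-k}z,s)\in P_u\cap\varphi_{-t}P_v$ for $0\le s\le\theta^k$. Summing over $w$ gives
$$\nu(P_u\cap\varphi_{-t}P_v)\ge C^{-1}\theta^k\,m[u]\,m[v]\,\Xi.$$

Take Lipschitz functions with values in $[0,1]$ that equal $1$ on $P_u$ and $P_v$, vanish off $\widetilde P_u$ and $\widetilde P_v$ respectively, and have norm $O(e^{C_2k})$. Exponential mixing and (13) give
$$\nu(P_u\cap\varphi_{-t}P_v)\le C\theta^{2k}m[u]m[v]+Ce^{2C_2k-ct}.$$
Since $m[u],m[v]\ge e^{-Ck}$ and $t\ge n\min r$, we obtain
$$\Xi\le C\theta^k+Ce^{C_3k-cn\min r}.$$
Taking $k=\lfloor\gamma n\rfloor$, with $\gamma>0$ small, proves (NC). ∎

### 5.2. Reeb flows in dimension three

**Proposition 11.** The coding of any basic set of a smooth three-dimensional Reeb flow satisfies (NC).

*Proof.* Let $m$ be the measure of maximal entropy of $\sigma$, and let $h_0>0$ be its entropy. Paths of $n$ edges have mass $\asymp e^{-h_0n}$. Let $q$ bound the cardinality of the fibres of $\pi$.

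Fix $y$ and a large $n$. Write each path with $\Lambda(y,y[w])=0$ as $w^-w^0w^+$, where the central part $w^0$ has a large fixed length. For fixed $w^0$, the pairs $(w^-,w^+)$ are the edges of a bipartite graph with $O(e^{h_0n/2})$ vertices. We claim that this graph contains no $K_{q+1,q+1}$.

Suppose it does, and move the origin to the middle of $w^0$. Since $\pi$ is at most $q$-to-one, we can choose two pasts and two futures with the following properties. The four combined sequences $z^{ij}$, with past $i$ and future $j$, have pairwise vanishing $\Lambda$. The points $x^{ij}=\pi(z^{ij},0)$ satisfy $x^{21}\ne x^{11}$ and $x^{12}\ne x^{11}$.

These four points lie close together in one transversal disc of the Markov partition. The circuit
$$x^{11}\to x^{21}\to x^{22}\to x^{12}\to x^{11}$$
runs alternately along local stable and unstable curves of that disc. Distinct local curves of the same kind are disjoint, and a stable and an unstable curve meet only once. So the circuit is a Jordan curve.

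Let $\omega$ be the contact form. Since $d\omega$ is an area form on the disc, Stokes's theorem gives $\oint\omega\ne0$.

We now compute this integral as in [KB]. Write $r_l^{ij}=r(\sigma^lz^{ij})$. Sliding the first arc along the flow onto the strong stable curve of $x^{11}$ moves its endpoint by the time $\sum_{l\ge0}(r_l^{21}-r_l^{11})$. The invariant form $\omega$ vanishes on strong stable and unstable curves, and equals $1$ on the Reeb field. So the integral over the first arc is $-\sum_{l\ge0}(r_l^{21}-r_l^{11})$. In the same way, the integral over the second arc is $\sum_{l<0}(r_l^{22}-r_l^{21})$. Adding all four arcs gives
$$\oint\omega=\sum_{l\in\mathbb Z}\big(r_l^{11}+r_l^{22}-r_l^{12}-r_l^{21}\big)=\Lambda(z^{12},z^{11})+\Lambda(z^{21},z^{22})=0.$$
This contradiction proves the claim.

By the Kővári–Sós–Turán theorem [KST], a bipartite graph on $v$ vertices without $K_{q+1,q+1}$ has $O(v^{2-1/(q+1)})$ edges. Summing over the finitely many $w^0$, the mass in (NC) is at most $Ce^{-h_0n/(2q+2)}$. ∎

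## 6. Proofs of Theorems B and C

**Lemma 12.** Let $0<h=h(Y)<\infty$. If every free flow $X$ with $h(X)<h$ embeds in $Y$, then $Y$ is Borel universal.

*Proof.* Let $X$ be free, with all ergodic entropies less than $h$, and slice it by (F4). Let $Y_0$ be the free part of $Y$, with time rescaled so that $h(Y_0)=t_1$. Rescaling preserves the class of free null flows, so every such flow embeds in $Y_0$.

Embed each of $X_1\sqcup Y_0,X_2,X_3,\dots$ in $Y$. The images are Borel, and their pairwise intersections are null. For $j\ge2$, remove from $X_j$ the preimage of all earlier images. The union of the removed sets is a free null flow. Embed it through the reserved copy of $Y_0$. ∎

**Proof of Theorem B.** Case 1 follows from Proposition 10, Theorem 6 and Lemma 12.

For case 2 we use Katok's horseshoe theorem in its version for flows [Ka, LY, LS]: a smooth flow without fixed points on a closed 3-manifold, with entropy $h>0$, has basic sets of entropy arbitrarily close to $h$. By Proposition 11 and Theorem 6, every free $X$ with $h(X)<h$ embeds in one of them. Now apply Lemma 12. ∎

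**Proof of Theorem C.** The two invariants are clearly necessary. Conversely, suppose that they agree for $Y$ and $Y'$, and let $h$ be the common entropy.

In case 1 of Theorem B, the measure of maximal entropy is unique and Bernoulli [BR, Ra, LLS]. In case 2, there are at most countably many ergodic measures of maximal entropy, and each is Bernoulli [LS, LLS]. Bernoulli flows of equal entropy are isomorphic [Or]. Such an isomorphism can be realized as an equivariant Borel bijection between invariant conull Borel sets [Zi, Appendix B].

Let $U$ be a disjoint union of copies of the free part of $Y$, rescaled to have entropies $t_j<h$ with $t_j\to h$. By Lemma 12, $U$ is Borel universal with $h(U)=h$. All its ergodic measures have entropy less than $h$. So $U$ embeds in both $Y$ and $Y'$, and its images have measure zero for every measure of maximal entropy.

Pair the ergodic measures of maximal entropy of $Y$ with those of $Y'$. In each flow, they are carried by pairwise disjoint invariant Borel sets. We obtain Borel isomorphic invariant subsets $Z,Z'$ of the free parts that carry all these measures. After shrinking, they are disjoint from the copies of $U$.

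The complements of $Z$ and $Z'$ in the free parts have all ergodic entropies less than $h$, so both embed in $U$. Both also contain a copy of $U$, so they embed in each other. The Cantor–Bernstein construction uses only invariant Borel sets, and gives an isomorphism between them. Together with $Z\cong Z'$, this proves the first assertion.

A geodesic flow in negative curvature has countably many periodic orbits. So the periodic parts of two such flows are isomorphic exactly when the length spectra agree. The length spectrum also determines the entropy, as the exponential growth rate of the number of periodic orbits [Bo]. The measure of maximal entropy is unique, so the second assertion follows from the first. ∎

## 7. Proof of Theorem D

For $y\in\{0,1\}^{\mathbb Z}$, let $k(y)=\inf\{i\ge0:y_i=1\}$. Define
$$r(y)=2^{-k(y)}\big\lfloor2^{k(y)}\sqrt2\big\rfloor,$$
with $r(y)=\sqrt2$ if $k(y)=\infty$. If two sequences agree on $[0,n)$, their roofs differ by at most $2^{-n}$. So $r$ is Hölder. The two constant sequences give periods $1$ and $\sqrt2$, so the suspension is topologically mixing.

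Consider the free flow $\varphi_t(x)=x+t(\sqrt2,\sqrt3)$ on $\mathbb T^2$. It has entropy zero, and $\varphi_1$ is minimal. Suppose that $f$ embeds it in the suspension.

The Borel map $f$ restricts to a continuous map on a dense $G_\delta$ set $G$, which we may take to be $\varphi_1$-invariant. Let $x\in G$. Since $f(x)$ is not periodic, its orbit meets the open set
$$O=\{(y,s):y_0=1,\ 0<s<1\},$$
say at time $t_0$. By continuity of $f|_G$ and minimality of $\varphi_1$, the integers $n$ with $\varphi_{t_0+n}f(x)\in O$ have bounded gaps. Hence the runs of zeros in the sequence underlying $f(x)$ have bounded length.

Let $X_k$ be the flow-invariant Borel set on which these runs have length at most $k$. The sets $X_k$ cover $G$, so some $X_k$ is nonmeagre. By the topological zero–one law, it is comeagre.

Along the orbits in $f(X_k)$, all roof values lie in $2^{-k}\mathbb Z$. Writing $f(x)=(y,s)$, we therefore get a Borel function $F(x)=\exp(2\pi i\,2^ks)$ on $X_k$ with
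$$F(\varphi_tx)=e^{2\pi i\,2^kt}F(x).$$
It is $\varphi_1$-invariant, hence constant on a comeagre set. But $F\circ\varphi_t=-F$ for $t=2^{-k-1}$, and $\varphi_t$ preserves comeagre sets. This is a contradiction. ∎

Thus the null set in Theorem A cannot be omitted in general. We leave open whether it can be omitted for every smooth mixing Anosov flow. By Theorem B, this would follow from the Bowen–Ruelle conjecture on exponential mixing.

## References

[B+] J. Buzzi et al., *Open questions in descriptive set theory and dynamical systems*, arXiv:2305.00248.

[BB] M. Boyle, J. Buzzi, *The almost Borel structure of surface diffeomorphisms, Markov shifts and their factors*, J. Eur. Math. Soc. 19 (2017).

[Bo] R. Bowen, *Periodic orbits for hyperbolic flows*, Amer. J. Math. 94 (1972); *Symbolic dynamics for hyperbolic flows*, ibid. 95 (1973).

[BR] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).

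[Bu1] D. Burguet, *Symbolic extensions and uniform generators for topological regular flows*, arXiv:1812.04285.

[Bu2] D. Burguet, *Topological and almost Borel universality for systems with the weak specification property*, Ergodic Theory Dynam. Systems 40 (2020).

[CM] N. Chandgotia, T. Meyerovitch, *Borel subsystems and ergodic universality for compact $\mathbb Z^d$-systems via specification and beyond*, arXiv:1903.05716.

[Fr] E. Franco, *Flows with unique equilibrium states*, Amer. J. Math. 99 (1977).

[H1] M. Hochman, *Isomorphism and embedding of Borel systems on full sets*, Acta Appl. Math. 126 (2013).

[H2] M. Hochman, *Every Borel automorphism without finite invariant measures admits a two-set generator*, J. Eur. Math. Soc. 21 (2019); arXiv:1508.02335.

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[KB] A. Katok, with K. Burns, *Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems*, Ergodic Theory Dynam. Systems 14 (1994).

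[KST] T. Kővári, V. Sós, P. Turán, *On a problem of K. Zarankiewicz*, Colloq. Math. 3 (1954).

[Kr] W. Krieger, *On entropy and generators of measure-preserving transformations*, Trans. Amer. Math. Soc. 149 (1970).

[LLS] F. Ledrappier, Y. Lima, O. Sarig, *Ergodic properties of equilibrium measures for smooth three dimensional flows*, Comment. Math. Helv. 91 (2016).

[LY] Z. Lian, L.-S. Young, *Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces*, J. Amer. Math. Soc. 25 (2012).

[LS] Y. Lima, O. Sarig, *Symbolic dynamics for three-dimensional flows with positive topological entropy*, J. Eur. Math. Soc. 21 (2019).

[Li] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).

[Or] D. Ornstein, *The isomorphism theorem for Bernoulli flows*, Adv. Math. 10 (1973).

[Ot] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).

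[PP] W. Parry, M. Pollicott, *Zeta functions and the periodic orbit structure of hyperbolic dynamics*, Astérisque 187–188 (1990).

[QS] A. Quas, T. Soo, *Weak mixing suspension flows over shifts of finite type are universal*, J. Mod. Dyn. 6 (2012).

[Ra] M. Ratner, *Anosov flows with Gibbs measures are also Bernoullian*, Israel J. Math. 17 (1974).

[Ru] D. Rudolph, *A two-valued step coding for ergodic flows*, Math. Z. 150 (1976).

[Sl] K. Slutsky, *Regular cross sections of Borel flows*, J. Eur. Math. Soc. 21 (2019).

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).

[Va] V. S. Varadarajan, *Groups of automorphisms of Borel spaces*, Trans. Amer. Math. Soc. 109 (1963).

[Vi] M.-F. Vignéras, *Variétés riemanniennes isospectrales et non isométriques*, Ann. of Math. 112 (1980).

[Wa] V. M. Wagh, *A descriptive version of Ambrose's representation theorem for flows*, Proc. Indian Acad. Sci. Math. Sci. 98 (1988).

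[Zi] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
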